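\documentclass[a4paper,12pt]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\setlist[enumerate]{label=(\arabic*)}
\numberwithin{equation}{section}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Roman{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{mainremark}{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HS}{\mathbb{H}}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\ut}{\underline{\tau}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\rk}{rk}
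\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Taylor coefficients of modular forms at algebraic points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subtitle{Two thirds of the modular Lindemann--Weierstrass conjecture for quartic fields}

\begin{document}
\maketitle

{\small\noindent
\textbf{Abstract:}
The modular Lindemann--Weierstrass conjecture predicts that the $3r$ values of $j$, $j'$, and $j''$ at $r$ inequivalent, non-quadratic algebraic points are algebraically independent. We prove that at least $2r$ of them are algebraically independent if the points lie in one quartic field. For points that each generate a given number field of degree $m\ge4$, the values of $j$ and $j'$ alone have transcendence degree at least $r^{1/(m-3)}/11-2$. The proofs use theta functions on complex Lie groups that are close to being compact.\\[.4em]
\textbf{Taylor coefficients $\cdot$ quasimodular forms $\cdot$ algebraic independence $\cdot$ theta functions}\\
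\textbf{MSC Primary: 11J91 $\cdot$ MSC Secondary: 11F11, 11J85, 11J89}
}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

Differential equations reduce the Taylor expansion of a modular form to finitely many numbers. Mertens and Raum~\cite{MR} realize mixed mock modular forms, higher order modular forms, and iterated Eichler--Shimura integrals as components of vector-valued modular forms. They obtain recursions for the Taylor coefficients of all of these, whose input is the Taylor expansion of quasimodular forms of level~$1$. At a point~$\tau$ of the upper half plane~$\HS$, this input comes down to $E_2(\tau)$, $E_4(\tau)$, $E_6(\tau)$ or, after normalizing by powers of~$\pi$, to $j(\tau)$, $j'(\tau)$, $j''(\tau)$. Recursions bound the field generated by an expansion from above. The present paper bounds it from below.

Call two points of $\HS$ \emph{equivalent} if an element of $\mathrm{GL}_2(\QQ)$ maps one to the other. Given $\tau_1,\ldots,\tau_r\in\HS$, set
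\begin{align*}
 t_1&:=\trdeg\,\QQ\big(j(\tau_i),\,j'(\tau_i)\,:\,1\le i\le r\big),\\
 t_2&:=\trdeg\,\QQ\big(j(\tau_i),\,j'(\tau_i),\,j''(\tau_i)\,:\,1\le i\le r\big).
\end{align*}
If the $\tau_i$ are algebraic, not quadratic, and pairwise inequivalent, one expects that $t_2=3r$. This modular analogue of the Lindemann--Weierstrass theorem is the case of algebraic arguments of the modular Schanuel conjecture with derivatives; see Conjecture~8.3 of~\cite{Pil} and Conjecture~6.14 of~\cite{AEK}. It is a consequence of the Grothendieck--Andr\'e period conjecture~\cite{Ber,AEK}.

The functional version of the conjecture is a theorem of Pila and Tsimerman~\cite{PT}. For values, Schneider~\cite{Sch} proved that each $j(\tau_i)$ is transcendental. Chudnovsky~\cite{Chu} showed that two of $E_2(\tau)$, $E_4(\tau)$, $E_6(\tau)$ are algebraically independent for every~$\tau$, and Nesterenko~\cite{Nes} obtained three after adjoining $e^{2\pi i\tau}$. These results concern one point at a time, and we know of no published lower bound for $t_2$ that grows with~$r$. For quartic fields we obtain two thirds of the conjectured value.

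\begin{maintheorem}\label{thm:quartic}
Let $K\subset\CC$ be a quartic field, and let $\tau_1,\ldots,\tau_r\in K\cap\HS$ be pairwise inequivalent and not quadratic. Then at least $2r$ of the $3r$ numbers
\[
 j(\tau_i),\quad j'(\tau_i),\quad j''(\tau_i),\qquad 1\le i\le r,
\]
are algebraically independent.
\end{maintheorem}

In higher degree we still obtain unbounded transcendence degree, even without second derivatives.

\begin{maintheorem}\label{thm:general}
Let $K\subset\CC$ be a number field of degree $m\ge4$, and let $\tau_1,\ldots,\tau_r\in\HS$ be pairwise inequivalent with $\QQ(\tau_i)=K$ for all~$i$. Then
\[
 \trdeg\,\QQ\big(j(\tau_i),\,j'(\tau_i)\,:\,1\le i\le r\big)
 \;\ge\;\tfrac1{11}\,r^{1/(m-3)}-2 .
\]
\end{maintheorem}

\begin{mainremark}
\begin{enumerate}
\item Theorem~\ref{thm:quartic} applies, for instance, to the points $\sqrt2+n\sqrt{-1}$ with $1\le n\le r$. They are inequivalent, since their conjugates have cross-ratio $-2/n^2$.

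\item Theorem~\ref{thm:general} yields a finiteness statement of Schneider--Lang type over fields of any finite transcendence degree. If $F\subset\CC$ is such a field and $K$ is any number field, then the points $\tau\in K\cap\HS$ with $j(\tau),j'(\tau)\in F$ fall into finitely many equivalence classes. Indeed, $K$ has finitely many subfields, and each subfield of degree at most~$3$ contributes at most one class (cf.\ Lemma~\ref{la:orbits}).

\item In both theorems, $j$ may be replaced by any nonconstant modular function with algebraic Fourier coefficients for a finite index subgroup of $\mathrm{SL}_2(\ZZ)$. Such a function is algebraic over $\Qbar(j)$, and the $j(\tau_i)$ are transcendental. Theorem~\ref{thm:quartic} also implies that at least $2r-1$ of the numbers $E_2(\tau_i)$, $E_4(\tau_i)$, $E_6(\tau_i)$ are algebraically independent.

\item We do not prove the full conjecture, and we obtain nothing new for the values $j(\tau_i)$ without derivatives.
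\end{enumerate}
\end{mainremark}

Both theorems follow from an inequality between transcendence degrees and invariants of linear algebra. From now on, $\tau_1,\ldots,\tau_r\in\HS$ are algebraic, not quadratic, and pairwise inequivalent. Choose multiplicities $h_i\ge0$ with sum $h\ge1$, and set
\[
 H:=\bigoplus_i\,(\QQ+\QQ\tau_i)^{h_i}\subset\CC^h .
\]
The \emph{defect} of a $\QQ$-subspace $\Lambda\subseteq H$ is
\[
 \delta(\Lambda):=2\dim_\CC\CC\Lambda-\dim_\QQ\Lambda ,
\]
which is the real codimension of $\RR\Lambda$ in $\CC\Lambda$. We call a subspace \emph{split} if its defect is~$0$. We call $\Lambda$ \emph{balanced} if
\[
 \dim_\QQ\,(\Lambda+H')/H'\;\ge\;\tfrac12\dim_\QQ H/H'
 \quad\text{for every split }H'\subseteq H .
\]
Write $\codim\Lambda=\dim_\QQ H/\Lambda$.

\begin{maintheorem}\label{thm:defect}
If $\Lambda\subseteq H$ is balanced, then
\[
 \codim\Lambda\le t_2\,\delta(\Lambda)
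 \qquad\text{and}\qquad
 \codim\Lambda\le 2(t_1+1)\,\delta(\Lambda).
\]
\end{maintheorem}

The case $r=2$ of Theorem~\ref{thm:quartic} shows how small defects arise. There is a M\"obius transformation over~$K$ that takes the three other conjugates of $\tau_1$ to those of~$\tau_2$. Viewed over~$\QQ$, it gives an isomorphism from $(\QQ+\QQ\tau_1)^4$ to $(\QQ+\QQ\tau_2)^4$ that is complex linear on a complex hyperplane. Its graph is balanced of codimension~$8$ and defect~$2$, so that $t_2\ge4$.

\begin{mainremark}
\begin{enumerate}
\item The proof of Theorem~\ref{thm:defect} follows the scheme of Waldschmidt~\cite{Wal}: an auxiliary function that is small on a ball, a zero estimate on a deformed algebraic group, and Philippon's criterion~\cite{Ph1}. Large transcendence degrees for values of elliptic functions go back to Masser and W\"ustholz~\cite{MW}.

\item The observation that an algebraic $\tau$ produces additional periodic functions is Schneider's~\cite{Sch}. Quasi-periodic functions enter algebraic independence in Chudnovsky's work~\cite{Chu}. Theta functions on quotients of $\CC^d$ by discrete subgroups are classical in the theory of toroidal groups~\cite{AK}.
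\end{enumerate}
\end{mainremark}

Section~\ref{sec:theta} treats theta functions on the span of a subspace. Theorem~\ref{thm:defect} is proved in Section~\ref{sec:connection}. In Section~\ref{sec:existence} we construct balanced subspaces of small defect, and deduce Theorems~\ref{thm:quartic} and~\ref{thm:general}.

\section{Preliminaries}

We fix normalizations and state the two results of Philippon on which we rely.

\subsection{Eisenstein series}

Set $P=2\pi iE_2$, $Q=(2\pi i)^2E_4$, and $R=(2\pi i)^3E_6$. Ramanujan's equations for the derivatives with respect to $\tau$ read
\begin{equation}\label{eq:ramanujan}
 P'=\frac{P^2-Q}{12},\qquad Q'=\frac{PQ-R}{3},\qquad R'=\frac{PR-Q^2}{2}.
\end{equation}
From $j=1728\,Q^3/(Q^3-R^2)$ we obtain
\[
 j'=-\frac{jR}{Q},\qquad Q=\frac{j'^{\,2}}{j(j-1728)},\qquad
 \frac{j''}{j'}=\frac P6-\frac{2R}{3Q}-\frac{Q^2}{2R}.
\]
Write $P_i,Q_i,R_i$ for the values at~$\tau_i$. Since $\tau_i$ is not quadratic, $Q_iR_i\ne0$. Hence $t_1$ is the transcendence degree of the field generated by all $Q_i,R_i$, and $t_2$ that of the field generated by all $P_i,Q_i,R_i$.

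\subsection{Taylor coefficients of the theta function}\label{ssec:taylor}

Let $\vartheta(z,\tau)$ be the odd Jacobi theta function with zeros $\ZZ+\ZZ\tau$. Fix $\varpi$ with $\varpi^2=2\pi i$, and set
\[
 \psi(z):=\varpi\,\vartheta(z/\varpi,\tau)\big/\partial_z\vartheta(0,\tau).
\]
For $a,b\in\ZZ$ we have
\begin{equation}\label{eq:psi-automorphy}
 \psi\big(z+\varpi(a\tau+b)\big)=(-1)^{a+b}\exp(-\pi ia^2\tau-\varpi az)\,\psi(z).
\end{equation}
In terms of the Weierstrass function $\sigma(z;g_2,g_3)$,
\begin{equation}\label{eq:psi-sigma}
 \psi(z)=\sigma\big(z;\,Q/12,\,-R/216\big)\exp(Pz^2/24).
\end{equation}
We use~\eqref{eq:psi-sigma} to define $\psi$ for arbitrary complex $P,Q,R$ with $Q^3\ne R^2$. The Taylor coefficients of $\psi$ at $0$ are then polynomials in $P,Q,R$.

The heat equation shows that $c_k:=\psi^{(2k+1)}(0)$ satisfies $c_0=1$ and $c_{k+1}=2c_k'+Pc_k/4$. As $E_2,E_4,E_6$ are algebraically independent functions, this recursion holds in $\QQ[P,Q,R]$ with the derivation~\eqref{eq:ramanujan}. Induction gives the next lemma.

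\begin{lemma}\label{la:heights}
The polynomial $12^n\psi^{(n)}(0)$ lies in $\ZZ[P,Q,R]$ and has degree at most~$n$. The absolute values of its coefficients have sum at most $\exp(O(n\log(n+1)))$. Setting $P=0$, the same holds for $\sigma$.
\end{lemma}

\subsection{Vector extensions}\label{ssec:extension}

Let $P,Q,R$ be arbitrary with $Q^3\ne R^2$. Let $\Omega$ be the zero lattice of~$\psi$, and $\wp$ its Weierstrass function. For $\omega\in\Omega$ we have
\begin{equation}\label{eq:general-automorphy}
 \psi(z+\omega)=\chi(\omega)\exp\big(\eta(\omega)(z+\omega/2)\big)\,\psi(z).
\end{equation}
Here $\eta$ is additive, and $\chi(\omega)$ equals $1$ on $2\Omega$ and $-1$ elsewhere. By Legendre's relation, the vectors $(\omega,-\eta(\omega))$ span $\CC^2$ over~$\CC$. The quotient of $\CC^2$ by these vectors is the universal vector extension of $\CC/\Omega$.

Use coordinates $(z,w)$, and set $\xi=w+\psi'(z)/\psi(z)$. The entire functions
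\[
 \psi^3\cdot\big(1,\ \wp,\ \wp',\ \xi,\ \wp'\xi+2\wp^2\big)
\]
embed this algebraic group into $\PP^4$ (cf.~\cite{Ser}). The first three give its projection to $\CC/\Omega\subset\PP^2$. The embedded groups form an algebraic family over $\{Q^3\ne R^2\}$.

\subsection{A criterion and a zero estimate}

The following is a special case of Th\'eor\`eme~2.11 of~\cite{Ph1}.

\begin{theorem}[Philippon]\label{thm:criterion}
Let $\theta\in\CC^n$ and $u>1$. Suppose that for every large integer $T$ there is a finite family of polynomials in $\ZZ[X_1,\ldots,X_n]$ with these properties:
\begin{enumerate}
\item Their degrees and the logarithms of their heights are $O(T\log T)$.
\item Their absolute values at $\theta$ are at most $\exp(-T^u/2)$.
\item They have no common zero within distance $e^{-T}$ of~$\theta$.
\end{enumerate}
Then $\trdeg\QQ(\theta)\ge u-1$.
\end{theorem}

The next statement is a special case of Th\'eor\`eme~2.1 of~\cite{Ph2}. Degrees in products of projective spaces refer to the Segre embedding.

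\begin{theorem}[Philippon]\label{thm:zero}
Let $G=G_1\times\cdots\times G_h$ be a product of connected commutative algebraic groups over~$\CC$, each embedded in a projective space. Let $V\subseteq\Lie G$ be a subspace and $\Sigma\subset G$ a finite subgroup. Suppose that a form of multidegree $(\Delta,\ldots,\Delta)$ does not vanish on all of~$G$, but vanishes to order greater than $T$ along $V$ at each point of~$\Sigma$. Then there is a connected algebraic subgroup $G'\ne G$ with
\[
 T^{\dim V/(V\cap\Lie G')}\cdot\#\big(\Sigma/(\Sigma\cap G')\big)\cdot\deg G'
 \;\le\;C\,\Delta^{\dim G/G'}.
\]
The constant $C$ depends only on the dimensions and degrees of the $G_\nu$, and on the degrees of forms that describe their addition laws.
\end{theorem}

We apply this to products of Weierstrass cubics and to products of the groups in Section~\ref{ssec:extension}. Both vary in algebraic families, whose addition laws are given by finitely many formulas. Thus $C$ can be chosen to depend only on~$h$.

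\subsection{Equivalent points}

\begin{lemma}\label{la:orbits}
Suppose that $\tau$ and $\tau'$ each generate the same number field $K$ of degree at least~$3$. If one M\"obius transformation maps $\iota(\tau)$ to $\iota(\tau')$ for all embeddings $\iota$ of~$K$, then $\tau$ and $\tau'$ are equivalent.
\end{lemma}
\begin{proof}
The transformation is unique and defined over~$\Qbar$. Its Galois conjugates have the same property. If we scale one of its matrix entries to~$1$, all entries are therefore rational.
\end{proof}

\section{Theta functions on balanced subspaces}\label{sec:theta}

Let $\ut\in\HS^h$ be the vector in which $\tau_i$ occurs $h_i$ times. Products of vectors are taken componentwise, and a dot denotes the standard bilinear form. Thus $H=\{a\ut+b:a,b\in\QQ^h\}$.

\subsection{Split subspaces and direct sums}

A split subspace is the rational homology of an abelian subvariety of $\prod_i(\CC/(\ZZ+\ZZ\tau_i))^{h_i}$. The factors have no complex multiplication and are pairwise non-isogenous. Hence the split subspaces are exactly those of the form
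\begin{equation}\label{eq:split}
 H_N:=\{a\ut+b:a,b\in N\},\qquad N=\bigoplus_iN_i,\quad N_i\subseteq\QQ^{h_i}.
\end{equation}
We write $N_\CC=\CC H_N$ for the complex span of~$N$.

\begin{lemma}\label{la:sums}
If $\Lambda_1\subseteq H_1$ and $\Lambda_2\subseteq H_2$ are balanced, then so is $\Lambda_1\oplus\Lambda_2\subseteq H_1\oplus H_2$.
\end{lemma}
\begin{proof}
Let $H'\subseteq H_1\oplus H_2$ be split. Its intersection $H_1'$ with $H_1$ and its projection $H_2'$ to $H_2$ are split. In the exact sequence
\[
 0\longrightarrow H_1/H_1'\longrightarrow(H_1\oplus H_2)/H'\longrightarrow H_2/H_2'\longrightarrow0,
\]
the image of $\Lambda_1\oplus\Lambda_2$ contains the image of $\Lambda_1$ and maps onto the image of~$\Lambda_2$.
\end{proof}

\subsection{Small theta functions}

Until the end of Section~\ref{sec:connection}, fix a balanced subspace $\Lambda$. Set
\[
 W=\CC\Lambda,\qquad d=\dim_\CC W,\qquad\delta=\delta(\Lambda),\qquad
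 \Gamma=\varpi\big(\Lambda\cap(\ZZ^h\ut+\ZZ^h)\big).
\]
Implied constants may depend on $\ut$ and~$\Lambda$. The group $\Gamma$ is discrete in~$W$, and $\RR\Gamma$ has real codimension~$\delta$ in $W$. Let $\rho(z)$ be the Euclidean distance from $z\in W$ to~$\RR\Gamma$.

Let $\psi_\nu$, $\sigma_\nu$, $\wp_\nu$ be the functions attached to the $\nu$-th entry of~$\ut$. For $z\in\CC^h$, set
\[
 \Psi(z)=\prod_\nu\psi_\nu(z_\nu),\qquad
 \varphi(z)=\pi\sum_\nu\frac{(\Im(z_\nu/\varpi))^2}{\Im\ut_\nu}.
\]
By~\eqref{eq:psi-automorphy}, $|\Psi|e^{-\varphi}$ is periodic for $\varpi(\ZZ^h\ut+\ZZ^h)$, and hence bounded. A \emph{theta function of order $k\ge1$} is an entire function $f$ on $W$ such that $f/\Psi^k$ is formally $\Gamma$-periodic; that is, $f$ has the same factors of automorphy under $\Gamma$ as~$\Psi^k$. For $c\in\{1,2\}$, set
\[
 \|f\|_c=\sup_{z\in W}\,|f(z)|\exp\big(-k\varphi(z)-ck\rho(z)^2\big).
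\]
The function under the supremum is $\Gamma$-periodic. The point of the next proposition is that the exponent of $U$ depends on $\delta$ and not on~$d$.

\begin{proposition}\label{prop:small}
There is a constant $C_1$ such that the following holds for all large $U\ge k$. Let $f_1,\ldots,f_M$ be theta functions of order $k$ with $\|f_\alpha\|_1\le e^U$, where
\[
 M\ge C_1\,k^{d-\delta/2}\,U^{1+\delta/2}.
\]
Then there are $p_\alpha\in\{0,\pm1\}$, not all zero, such that $\big\|\sum p_\alpha f_\alpha\big\|_2\le e^{-U}$.
\end{proposition}
\begin{proof}
Let $\epsilon>0$ be a small constant. Choose a finite set $\mathcal N\subset W$ such that every $z$ with $\rho(z)^2\le3U/k$ lies within distance $\epsilon k^{-1/2}$ of $\mathcal N+\Gamma$. Since $\RR\Gamma/\Gamma$ is compact, we can achieve
\[
 \#\mathcal N\ll k^d\,(U/k)^{\delta/2}.
\]
After discarding functions, we may assume that $M\le e^U$. Let $q=\varphi+2\rho^2$, which is a real quadratic form on~$W$.

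Consider the $2^M$ sums of subfamilies of the~$f_\alpha$. Their values on $\mathcal N$, multiplied by $e^{-kq}$, have absolute value at most~$e^{2U}$. Cover the disc of this radius by $O(e^{6U})$ sets of diameter $e^{-U}/3$. If $C_1$ is large, the box principle provides two subfamilies whose values lie in the same set at each point of $\mathcal N$. Their difference $f=\sum p_\alpha f_\alpha$ satisfies
\[
 |f|e^{-kq}\le e^{-U}/3\ \text{ on }\mathcal N,\qquad\|f\|_1\le e^{2U}.
\]

The function $|f|e^{-kq}$ attains its supremum $\|f\|_2$ at some point~$z_0$. If $\rho(z_0)^2>3U/k$, then $\|f\|_2\le e^{-3U}\|f\|_1\le e^{-U}$.

Otherwise, write $q(z_0+v)=q(z_0)+\Re\lambda(v)+q(v)$ with $\lambda$ complex linear. The entire function
\[
 f_0(v)=f(z_0+v)\exp\big(-kq(z_0)-k\lambda(v)\big)
\]
satisfies $|f_0(0)|=\|f\|_2$ and $|f_0(v)|\le e^{kq(v)}\|f\|_2$. Apply Cauchy's estimate on the ball of radius~$k^{-1/2}$. If $\epsilon$ is small in terms of $q$ alone, we obtain
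\[
 |f(z_0+v)|e^{-kq(z_0+v)}=|f_0(v)|e^{-kq(v)}\ge\|f\|_2/3
 \quad\text{for }|v|\le\epsilon k^{-1/2}.
\]
One such point $z_0+v$ lies in $\mathcal N+\Gamma$. Hence $\|f\|_2\le e^{-U}$.
\end{proof}

\subsection{Two families of theta functions}\label{ssec:families}

Let $V\subseteq\CC^h\times\CC^h$ be the complex span of the vectors $(a\ut+b,\,a)$ with $a,b\in\QQ^h$ and $a\ut+b\in\Lambda$. The map $(a,b)\mapsto(a\ut+b,a)$ is an automorphism of~$\CC^{2h}$, so $\dim_\CC V=\dim_\QQ\Lambda$. The first projection maps $V$ onto~$W$, with kernel $\{0\}\times V_0$, say. Let
\[
 Y=\{y\in\CC^h:y\cdot V_0=0\},\qquad
 g:=\dim Y=h-\dim_\QQ\Lambda+d=\tfrac12(\codim\Lambda+\delta).
\]
There is a bilinear form $\ell$ on $Y\times W$ such that $\ell(y,z)=y\cdot w$ for all $(z,w)\in V$. Since $\ut$ is algebraic, $W$, $Y$, and $\ell$ are defined over~$\Qbar$. Fix bases $y_1,\ldots,y_g$ of $Y$ and $v_1,\ldots,v_d$ of $W$ with algebraic entries. Write $\partial_y^\alpha$ and $\partial_v^\beta$ for the iterated derivatives in these directions.

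Let $L\ge1$ be an integer. We consider two families, indexed by multi-indices $\alpha$ with entries in $\{0,\ldots,L-1\}$.

\paragraph{Case A}
This family consists of the $L^g$ functions
\[
 f_\alpha(z)=\partial_y^\alpha\Big(\Psi(z+y)\,e^{\ell(y,z)}\Big)\Big|_{y=0}.
\]
Translate $z$ by $\varpi(a\ut+b)\in\Gamma$. By~\eqref{eq:psi-automorphy}, the factor of automorphy of $\Psi(z+y)$ is that of $\Psi(z)$ times $e^{-\varpi a\cdot y}$. The function $e^{\ell(y,z)}$ acquires the factor $e^{\varpi a\cdot y}$. Hence every $f_\alpha$ is a theta function of order~$1$.

To bound it, reduce $z$ modulo $\Gamma$ so that $|z|\ll1+\rho(z)$. For bounded $y$ we then have
\[
 \big|\Psi(z+y)e^{\ell(y,z)}\big|\le\exp\big(\varphi(z)+O(1+\rho(z))\big).
\]
Cauchy's estimate in $y$ gives $\|f_\alpha\|_1\le\exp(O(L\log(L+1)))$.

\paragraph{Case B}
This family consists of the restrictions to $W$ of the $L^h$ functions
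\[
 f_\alpha(z)=\Psi(z)^{2L}\prod_\nu\wp_\nu(z_\nu)^{\alpha_\nu}.
\]
They are products of the entire functions $\psi_\nu^2$ and $\psi_\nu^2\wp_\nu$. Thus they are theta functions of order~$2L$ with $\|f_\alpha\|_1\le e^{O(L)}$.

\section{Connection to transcendence degrees}\label{sec:connection}

We first prove Theorem~\ref{thm:defect} with $\delta+2$ in place of~$\delta$. The loss will disappear on taking direct sums.

\begin{proposition}\label{prop:weak}
We have
\[
 (t_2+1)(\delta+2)\ge\codim\Lambda+\delta
 \qquad\text{and}\qquad
 2(t_1+1)(\delta+2)\ge\codim\Lambda .
\]
\end{proposition}

The first inequality comes from Case~A and the second from Case~B. The proof takes up the rest of this section.

\subsection{Auxiliary polynomials}\label{ssec:auxiliary}

Let $1\le L\le T$, and let $p_\alpha\in\{0,\pm1\}$ be not all zero. In Case~A, set $F=\sum p_\alpha f_\alpha$. In Case~B, set
\[
 F=\sum_\alpha p_\alpha\prod_\nu\sigma_\nu^{2L}\wp_\nu^{\alpha_\nu}.
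\]
By~\eqref{eq:psi-sigma}, the latter differs from $\sum p_\alpha f_\alpha$ by a factor of size $e^{O(L)}$ on any fixed ball.

Let $\theta$ be the vector that consists of the following numbers:
\begin{enumerate}
\item all $P_i,Q_i,R_i$ in Case~A, and all $Q_i,R_i$ in Case~B;
\item the entries of the basis vectors $y_\mu$ and $v_\kappa$, and the values $\ell(y_\mu,v_\kappa)$.
\end{enumerate}
The numbers in~(2) are algebraic. Hence $\trdeg\QQ(\theta)$ equals $t_2$ in Case~A and $t_1$ in Case~B.

For $|\beta|\le T$, expand $\partial_v^\beta F(0)$ by the Leibniz rule, using $\sigma^2\wp=\sigma'^2-\sigma\sigma''$ in Case~B. This gives $\exp(O(T\log T))$ terms. Up to sign, each is a product of $O(T)$ numbers from~(2) and of derivatives at $0$ of the $\psi_\nu$ or $\sigma_\nu$ of total order~$O(T)$. By Lemma~\ref{la:heights}, there is a constant $C_2\in\ZZ_{>0}$ such that
\begin{equation}\label{eq:polynomials}
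 12^{C_2T}\,\partial_v^\beta F(0)=\Pi_\beta(\theta),\qquad|\beta|\le T,
\end{equation}
for integer polynomials $\Pi_\beta$ of degree $O(T)$ and logarithmic height $O(T\log T)$.

\subsection{Perturbations}

A \emph{perturbation} is a point $\tilde\theta$ within distance $e^{-T}$ of $\theta$ that has the same coordinates~(2). A tilde indicates that a function is formed with the parameters $\tilde P_i,\tilde Q_i,\tilde R_i$ of~$\tilde\theta$ by means of~\eqref{eq:psi-sigma}. The spaces $V,W,Y$ and the form $\ell$ do not change. The expansion that led to~\eqref{eq:polynomials} is formal, so this equation also holds for $\tilde F$ and~$\tilde\theta$.

A lattice basis depends locally holomorphically on $g_2$ and $g_3$. For large~$T$, the lattice of $\tilde\wp$ at index $i$ is therefore $\tilde\omega_i(\ZZ+\ZZ\tilde\tau_i)$, where
\[
 \tilde\omega_i=\varpi+O(e^{-T}),\qquad\tilde\tau_i=\tau_i+O(e^{-T}).
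\]
Let $\tilde A\subset(\PP^2)^h$ be the product of these elliptic curves with multiplicities~$h_i$. It may have more abelian subvarieties than the unperturbed product. The next lemma shows that the additional ones have large degree.

\begin{lemma}\label{la:perturbed-split}
Fix $C_3>0$. For all large $T$ and all perturbations, every abelian subvariety $B\subseteq\tilde A$ of degree at most $T^{C_3}$ has Lie algebra $N_\CC$ for some $N$ as in~\eqref{eq:split}.
\end{lemma}
\begin{proof}
Let $h'=\dim B$. Up to bounded factors, the degree of $B$ is the covolume of its period lattice. The lengths of nonzero periods are bounded below. By Minkowski's second theorem, $B$ has $2h'$ linearly independent periods of length $\ll T^{C_3}$.

Let $(a_\mu,b_\mu)\in\ZZ^{2h}$ be the coordinates of these periods. The matrix with columns $a_\mu\tilde\ut+b_\mu$ has rank~$h'$. Its minors of size $h'+1$ are polynomials in the $\tilde\tau_i$ of bounded degree, with integer coefficients of size $T^{O(1)}$. Their values at the $\tau_i$ are consequently at most $T^{O(1)}e^{-T}$ in absolute value. Since the $\tau_i$ are algebraic, Liouville's inequality shows that these values vanish.

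The vectors $a_\mu\ut+b_\mu$ thus span a split subspace $H_N$. Then the $(a_\mu,b_\mu)$ span $N\oplus N$, and $\Lie B=N_\CC$.
\end{proof}

\subsection{Orders of vanishing}

\begin{lemma}\label{la:vanishing}
There is a constant $C_4\ge1$ such that the following holds for all large $T$, all $L\le T$, all nonzero $(p_\alpha)$, and all perturbations. If $\tilde F$ vanishes at $0\in W$ to order greater than~$T$, then $T\le C_4L$ in Case~A, and $T\le C_4L^2$ in Case~B.
\end{lemma}
\begin{proof}
We begin with Case~B. The nonzero polynomial $\sum p_\alpha\prod_\nu\tilde\wp_\nu^{\alpha_\nu}$ gives a form of multidegree $(L,\ldots,L)$ on~$\tilde A$. Its pullback to $W$ is $\tilde F\prod_\nu\tilde\sigma_\nu^L$. Theorem~\ref{thm:zero} with $\Sigma=\{0\}$ provides an abelian subvariety $B$ of dimension $h'<h$ such that
\[
 T^c\deg B\ll L^{h-h'},\qquad c=\dim W/(W\cap\Lie B).
\]
By Lemma~\ref{la:perturbed-split}, $\Lie B=N_\CC$. Since $\Lambda$ is balanced,
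\[
 2c\ge\dim_\QQ(\Lambda+H_N)/H_N\ge h-h'>0 .
\]
Hence $T\ll L^2$.

We treat Case~A in three steps.

\emph{Step 1: A form on the vector extension.}
Let $G\subset(\PP^4)^h$ be the product of the vector extensions of the factors of~$\tilde A$. On $\Lie G=\CC^h\times\CC^h$, define
\[
 \Phi(z,w)=\sum_\alpha p_\alpha\,\partial_y^\alpha\Big(\tilde\Psi(z+y)\,e^{y\cdot w}\Big)\Big|_{y=0}.
\]
This function is entire, and polynomial in $w$ of degree at most~$gL$. It is nonzero, since its top degree part in $w$ is $\tilde\Psi(z)$ times a nonzero polynomial in the independent linear forms $y_\mu\cdot w$. For $(z,w)\in V$ we have $\Phi(z,w)=\tilde F(z)$. By~\eqref{eq:general-automorphy}, translation by a period $(\omega,-\eta(\omega))$ of $G$ multiplies $\Phi(z,w)$ by the same factor as~$\tilde\Psi(z)$.

Let $n=\lceil\sqrt L\,\rceil$. Since $\chi(n\omega)=\chi(\omega)^{n^2}$, the function
\[
 \Phi(nz,nw)\big/\tilde\Psi(z)^{n^2}
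\]
is periodic. Substitute $w_\nu=\xi_\nu-\tilde\psi_\nu'/\tilde\psi_\nu$. The function becomes a polynomial of degree at most $gL$ in the~$\xi_\nu$. Its coefficients are elliptic in each $z_\nu$, with poles only at lattice points and of order at most $n^2+gL$. It is therefore a polynomial of degree $O(L)$ in the $\tilde\wp_\nu,\tilde\wp_\nu',\xi_\nu$.

Homogenize it to multidegree $(\Delta,\ldots,\Delta)$ with $n^2\le\Delta\ll L$. The pullback of the resulting form to $\Lie G$ is
\[
 \tilde\Psi(z)^{3\Delta-n^2}\,\Phi(nz,nw).
\]
The function $\Phi$ vanishes to order greater than $T$ along $V$ at~$0$, and hence at every period. Thus the form vanishes to that order along $V$ at all $n^{2h}$ points of $\Sigma=G[n]$.

\emph{Step 2: The obstructing subgroup.}
Let $G'$ be the subgroup given by Theorem~\ref{thm:zero}, and let $B$ be its image in~$\tilde A$. The map $G\to\tilde A$ is a linear projection, so $\deg B\le\deg G'\ll L^{2h}$. By Lemma~\ref{la:perturbed-split}, $\Lie B=N_\CC$. Set $h'=\dim B$.

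The kernel of $G'\to B$ is an algebraic subgroup of a vector group, and hence a vector group. In particular it is connected, so every period of $B$ lifts to a period of~$G'$. Legendre's relation now yields
\[
 N_\CC\times N_\CC\;\subseteq\;\Lie G'\;\subseteq\;N_\CC\times\CC^h .
\]
Since $G'\ne G$, we have $h'<h$. Write $\dim G'=2h'+s$ with $s\ge0$. The torsion of $G'$ injects into~$B$, so
\[
 \#\big(\Sigma/(\Sigma\cap G')\big)\ge n^{2(h-h')}\ge L^{h-h'}.
\]
With $c=\dim V/(V\cap\Lie G')$, the inequality in Theorem~\ref{thm:zero} gives
\begin{equation}\label{eq:obstruction}
 T^c\ll L^{h-h'-s}.
\end{equation}

\emph{Step 3: Use of balance.}
The automorphism $(a,b)\mapsto(a\ut+b,a)$ preserves $N_\CC\times N_\CC$. The image of $V$ modulo this space therefore has dimension
\[
 \dim_\QQ(\Lambda+H_N)/H_N\ge h-h'.
\]
It follows that $c\ge h-h'-s$. Moreover $\Lambda\not\subseteq H_N=H\cap N_\CC$, so $W\not\subseteq N_\CC$ and $c\ge1$. Now~\eqref{eq:obstruction} gives $T^c\ll L^c$, that is, $T\ll L$.
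\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:weak}]
Set
\[
 u_{\mathrm A}=\frac{\codim\Lambda+\delta}{\delta+2},\qquad
 u_{\mathrm B}=\frac{\codim\Lambda}{2(\delta+2)}.
\]
We have to show that $\trdeg\QQ(\theta)+1$ is at least $u_{\mathrm A}$ in Case~A and at least $u_{\mathrm B}$ in Case~B. We may assume that the bound in question exceeds~$1$. Fix $u>1$ below it, let $T$ be large, and set $U=T^u$.

In Case~A, choose $L=\lfloor T/(2C_4)\rfloor$. There are $L^g$ theta functions of order~$1$, and $u<u_{\mathrm A}$ means that $g>u(1+\delta/2)$.

In Case~B, choose $L=\lfloor\sqrt{T/(2C_4)}\rfloor$. There are $L^h$ theta functions of order $k=2L$. We have $h-d+\delta/2=\tfrac12\codim\Lambda$, and hence
\[
 L^h\big/k^{d-\delta/2}\gg T^{\codim\Lambda/4}.
\]
The condition $u<u_{\mathrm B}$ means that the last exponent exceeds $u(1+\delta/2)$.

In both cases Proposition~\ref{prop:small} applies. It gives coefficients $p_\alpha$ such that $|F|\le e^{-U+O(T)}$ on the unit ball of~$W$. By Cauchy's estimate, the polynomials in~\eqref{eq:polynomials} satisfy
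\[
 |\Pi_\beta(\theta)|\le\exp\big(-U+O(T\log T)\big)\le\exp(-T^u/2).
\]
Add to the $\Pi_\beta$ the minimal polynomials over $\ZZ$ of the coordinates~(2) of~$\theta$. For large $T$, a common zero within distance $e^{-T}$ of $\theta$ would be a perturbation for which $\tilde F$ vanishes to order greater than~$T$. By Lemma~\ref{la:vanishing} and the choice of~$L$, there is none. Theorem~\ref{thm:criterion} gives $\trdeg\QQ(\theta)\ge u-1$. We conclude by letting $u$ tend to $u_{\mathrm A}$ or~$u_{\mathrm B}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:defect}]
By Lemma~\ref{la:sums}, $\Lambda^n\subseteq H^n$ is balanced for every $n\ge1$. It has defect $n\delta$ and codimension $n\codim\Lambda$, while $t_1$ and $t_2$ are unchanged. Proposition~\ref{prop:weak} yields
\[
 (t_2+1)(n\delta+2)\ge n(\codim\Lambda+\delta),\qquad
 2(t_1+1)(n\delta+2)\ge n\codim\Lambda .
\]
Divide by $n$ and let $n\to\infty$.
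\end{proof}

\section{Existence of balanced subspaces of small defect}\label{sec:existence}

We now assume that each $\tau_i$ generates the same field~$K$. The subspaces will be built from polynomials in the cross-ratios of the conjugates of the~$\tau_i$.

\subsection{Restriction of scalars}

Let $E\subset\CC$ be a number field containing~$K$, and let $S\subseteq\{1,\ldots,r\}$ be nonempty. Take $h_i=[E:\QQ]$ for $i\in S$ and $h_i=0$ otherwise. Writing $X$ for $\tau_i$ in the first tensor factor, we identify
\[
 H=\bigoplus_{i\in S}(\QQ+\QQ\tau_i)\otimes_\QQ E=(E+EX)^S .
\]
By~\eqref{eq:split}, the split subspaces are $\bigoplus_i(N_i+N_iX)$ for $\QQ$-subspaces $N_i\subseteq E$. Set $c_i=\dim_\QQ E/N_i$. Then $\Lambda$ is balanced if and only if its image in each such quotient has dimension at least $\sum c_i$.

For an embedding $\iota$ of~$K$, let
\[
 F_\iota=\big\{(p_i)\in(\Qbar+\Qbar X)^S\,:\,p_i(\iota(\tau_i))=0\text{ for all }i\big\}.
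\]

\begin{lemma}\label{la:restriction}
Let $\Lambda\subseteq H$ be an $E$-subspace, and let $\overline\Lambda=\Qbar\otimes_E\Lambda$. Extend each embedding $\gamma$ of $E$ to an automorphism of $\Qbar$, and let $\iota(\gamma)$ be the restriction to $K$ of its inverse. Then
\[
 \delta(\Lambda)=\sum_\gamma\Big(\dim_E\Lambda-2\dim\big(\overline\Lambda\cap F_{\iota(\gamma)}\big)\Big).
\]
\end{lemma}
\begin{proof}
We have $\delta(\Lambda)=\dim_\QQ\Lambda-2s$, where $s$ is the dimension of the kernel of $\CC\otimes_\QQ\Lambda\to\CC^h$. This map is the direct sum over $\gamma$ of the maps $\CC\otimes_{E,\gamma}\Lambda\to\CC^S$ that evaluate the $i$-th component at $X=\tau_i$. They are defined over~$\Qbar$. Applying $\gamma^{-1}$ identifies their kernels over $\Qbar$ with $\overline\Lambda\cap F_{\iota(\gamma)}$.
\end{proof}

\subsection{Quartic fields}

\begin{proposition}\label{prop:quartic}
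If $K$ is quartic, there is a balanced subspace $\Lambda\subset(K+KX)^r$ of codimension $4r$ and defect at most~$2$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:quartic}]
Each $\tau_i$ generates~$K$. Proposition~\ref{prop:quartic} and Theorem~\ref{thm:defect} give $4r\le2t_2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:quartic}]
Let $\iota_0,\ldots,\iota_3$ be the embeddings of~$K$, with $\iota_0$ the inclusion. We compute in the ring~$\Qbar^r$. Set
\[
 x_\nu=(\iota_\nu(\tau_i))_i,\qquad[\mu\nu]=x_\mu-x_\nu,\qquad e_\nu=X-x_\nu .
\]
The brackets with $\mu\ne\nu$ are units, and $F_\nu:=F_{\iota_\nu}=\Qbar^re_\nu$. The elements
\[
 \mathsf a=[01][23],\qquad\mathsf b=[02][31],\qquad\mathsf c=[03][12]
\]
have sum~$0$. By Lemma~\ref{la:orbits}, the $r$ points $(\mathsf a_i:\mathsf b_i)\in\PP^1$ are distinct.

Let $\cR_k\subseteq\Qbar^r$ be the space of values at $(\mathsf a,\mathsf b)$ of binary forms of degree~$k$, and set $\cR_{-1}=0$. For $k<r$, the space $\cR_k$ projects isomorphically onto any $k+1$ coordinates.

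If $r=2k$, set $u_1=[23]e_1$, $u_2=[31]e_2$, and $u_3=[12]e_3$. The identity $[02]e_1-[01]e_2=[12]e_0$ and its permutations give
\[
 u_1+u_2+u_3=0,\qquad\mathsf bu_1-\mathsf au_2=[12][23][31]\,e_0 .
\]
Define
\[
 \overline\Lambda=\cR_{k-1}u_1\oplus\cR_{k-1}u_2 .
\]
It contains $\cR_{k-2}(\mathsf bu_1-\mathsf au_2)\subseteq F_0$ and $\cR_{k-1}u_\nu\subseteq F_\nu$ for $\nu=1,2,3$. Its intersections with $F_0,\ldots,F_3$ thus have dimensions at least $k-1,k,k,k$.

If $r=2k+1$, set $u_1=[02][03]e_1$, $u_2=[01][03]e_2$, and $u_3=[01][02]e_3$. Now
\[
 u_1-u_2=\mathsf c\,e_0,\qquad u_2-u_3=\mathsf a\,e_0 .
\]
Define
\[
 \overline\Lambda=\cR_ke_0\oplus\cR_{k-1}u_1 .
\]
It contains $\cR_ke_0$ and all three spaces $\cR_{k-1}u_\nu$. Its intersections with $F_0,\ldots,F_3$ have dimensions at least $k+1,k,k,k$.

In both cases $\dim\overline\Lambda=r$, and the four lower bounds add up to $2r-1$. An automorphism of $\Qbar$ over $K$ fixes $x_0$ and permutes $x_1,x_2,x_3$. Up to signs, it then permutes $\mathsf a,\mathsf b,\mathsf c$ and $u_1,u_2,u_3$. Hence it preserves~$\overline\Lambda$, and $\overline\Lambda$ descends to a $K$-subspace $\Lambda$ of dimension~$r$. Its codimension over $\QQ$ is~$4r$. In Lemma~\ref{la:restriction} with $E=K$, we have $\iota(\gamma)=\iota_0$ exactly when $\gamma=\iota_0$. Therefore
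\[
 \delta(\Lambda)\le4r-2(2r-1)=2 .
\]

It remains to show that $\Lambda$ is balanced. Given a split subspace, order the indices so that $c_1\ge\cdots\ge c_r$. Any two of the $e_\nu$ form a basis in each component. Hence $\Lambda$ projects onto the first $k$ components. If $r=2k$, its image in the quotient has dimension at least $2(c_1+\cdots+c_k)\ge\sum c_i$.

If $r=2k+1$, the kernel of this projection is a $K$-line. Over $\Qbar$ it is spanned by $e_0$ times a binary form of degree $k$ with zeros at the first $k$ points. Its component of index $k+1$ is therefore nonzero. One of the two coefficients of that component maps the line onto $K/N_{k+1}$. The image of $\Lambda$ thus has dimension at least
\[
 2(c_1+\cdots+c_k)+c_{k+1}\ge\sum c_i .\qedhere
\]
\end{proof}

\subsection{Fields of higher degree}

\begin{proposition}\label{prop:general}
Let $n=[K:\QQ]-3\ge1$, and let $k\ge0$ be an integer with $r\ge2\binom{k+n}{n}$. Then for suitable multiplicities there is a balanced subspace $\Lambda\ne H$ with
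\[
 \delta(\Lambda)\le\frac n{k+1}\,\codim\Lambda .
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Set $n=m-3$ and $x=(r/2)^{1/n}/e$. Then $x/2\ge r^{1/n}/(4e)\ge r^{1/n}/11$, so it suffices to show that $t_1\ge x/2-2$. We may assume that $x\ge1$. For $k=\lfloor n(x-1)\rfloor$ we have
\[
 \binom{k+n}{n}\le\Big(\frac{e(k+n)}n\Big)^n\le\frac r2 .
\]
Proposition~\ref{prop:general} and Theorem~\ref{thm:defect} give $2(t_1+1)\ge(k+1)/n>x-1$.
\end{proof}

For the proof of Proposition~\ref{prop:general} we need a standard consequence of Macaulay's theory of Hilbert functions.

\begin{lemma}\label{la:macaulay}
Given a finite subset of affine $n$-space, let $\phi(k)$ be the dimension of the space of functions on it that are given by polynomials of degree at most~$k$. Then
\[
 \phi(k+1)-\phi(k)\le\frac n{k+1}\,\phi(k).
\]
\end{lemma}
\begin{proof}
Homogenize and pass to an initial ideal. Then $\phi(k)$ counts the monomials of degree $k$ in $x_0,\ldots,x_n$ that lie outside a monomial ideal. For such a monomial $x^\mu$, give the pair $(x^\mu,x_\nu)$ the weight $\mu_\nu+1$. The total weight is $(k+n+1)\phi(k)$. Each monomial of degree $k+1$ outside the ideal arises as the product of pairs of total weight $k+1$. Hence $(k+1)\phi(k+1)\le(k+n+1)\phi(k)$.
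\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:general}]
Let $E$ be the Galois closure of~$K$, and number the embeddings of~$K$. For each~$i$, choose linear coordinates $(x,y)$ on $E+EX$ in which evaluation at the conjugates of $\tau_i$ is given, up to nonzero scalars, by
\[
 x,\quad y,\quad y-x,\quad y-\lambda_{i,1}x,\quad\ldots,\quad y-\lambda_{i,n}x .
\]
By Lemma~\ref{la:orbits}, the $r$ points $\lambda_i\in E^n$ are distinct.

For a set $I$ of indices, let $\rk I$ be the dimension of the space of functions on $\{\lambda_i:i\in I\}$ given by polynomials of degree at most~$k$. The set of all indices satisfies $\#I\ge2\rk I$. Let $S$ be a minimal nonempty set with this property. Every nonempty proper subset $I$ of $S$ has $\#I<2\rk I$. Removing one element from $S$ shows that $\#S=2\rk S$. Thus
\begin{equation}\label{eq:dense}
 \rk I\ge\tfrac12\#I\quad\text{for all }I\subseteq S .
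\end{equation}

Let $\cU_l\subseteq E^S$ be the space of functions given by polynomials of degree at most~$l$, and let $\phi(l)$ be its dimension. Define
\[
 \Lambda=\{(x,y):x,y\in\cU_k\}\subset(E+EX)^S .
\]
Then $\dim_E\Lambda=2\phi(k)=\#S$ and $\codim\Lambda=2\phi(k)[E:\QQ]>0$.

For the first three embeddings~$\iota$, the space $\overline\Lambda\cap F_\iota$ has dimension~$\phi(k)$. For each of the others, its dimension is that of the kernel of a map
\[
 \cU_k\longrightarrow\cU_{k+1}/\cU_k,\qquad(x_i)_i\longmapsto(\lambda_{i,\nu}x_i)_i .
\]
By Lemma~\ref{la:macaulay}, this is at least $\phi(k)-n\phi(k)/(k+1)$. Lemma~\ref{la:restriction} yields
\[
 \delta(\Lambda)\le[E:\QQ]\,\frac{2n\,\phi(k)}{k+1}=\frac n{k+1}\,\codim\Lambda .
\]

Finally, consider a split subspace, and order $S$ so that the $c_i$ decrease. Let $J$ be the set of indices $i$ for which the $i$-th coordinate on $\cU_k$ is linearly independent of the preceding coordinates. Then $\Lambda$ projects onto $(E+EX)^J$. Its image in the quotient therefore has dimension at least $2\sum_{i\in J}c_i$. Every initial segment $I$ of $S$ satisfies $\#(I\cap J)=\rk I\ge\tfrac12\#I$ by~\eqref{eq:dense}. Partial summation gives
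\[
 2\sum_{i\in J}c_i\ge\sum_{i\in S}c_i ,
\]
so $\Lambda$ is balanced.
\end{proof}

\end{document}
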